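# Extremes and Exceptional Times in Dynamical Last Passage Percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** If the weights of exponential last passage percolation are refreshed by independent Poisson clocks, the passage time $T_n$ becomes a stationary process with asymptotically Tracy–Widom marginals. We show that its maximum and minimum over a unit time interval are $4n+n^{1/3}(\log n)^{2/3}$ and $4n-4(n\log n)^{1/3}$, up to errors much smaller than its standard deviation. We also show that its law of the iterated logarithm fails at exceptional times, and we compute the Hausdorff dimension spectrum of these times. Both results rest on a general criterion: the dynamics visits a macroscopic rare event essentially if and only if its probability exceeds $n^{-1/3}$. The main step is a correlation-decorrelation transition that remains valid for events of polynomially small probability.

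## 1. Introduction

Let $\omega=(\omega_z)_{z\in\mathbb Z^2}$ be independent exponential variables of mean one. The *weight* of an up-right path is the sum of $\omega_z$ over its sites, the first site excluded. The *passage time* $T(u,v)$ is the largest weight of a path from $u$ to $v$, and the maximizing path is the *geodesic*. Put $T_n=T((0,0),(n,n))$.

By [Jo], $T_n+\omega_{(0,0)}$ is distributed as the largest eigenvalue of a square complex Wishart matrix of size $n+1$, and
$$T_n=4n+2^{4/3}n^{1/3}\chi_n,$$
where $\chi_n$ converges in law to $\mathrm{TW}_2$. The almost sure behaviour is also known. As $n\to\infty$, the largest upward and downward deviations of $T_n$ from $4n$ have orders $n^{1/3}(\log\log n)^{2/3}$ and $n^{1/3}(\log\log n)^{1/3}$. The constants in this law of the iterated logarithm were found in [BBBK].

In *dynamical* last passage percolation, each weight is replaced by an independent copy at rate one. We write $\omega(s)$ for the configuration at time $s$, and $T_s(u,v)$ and $T_n(s)$ for its passage times. Two basic questions arise for any dynamics of this kind. How far from its typical value does an observable get in unit time? Which almost sure properties fail at exceptional times? For sums of independent variables, the law of the iterated logarithm has no exceptional times [BHPS]. Critical percolation on the triangular lattice, on the other hand, has an infinite cluster at exceptional times [SS], and their dimension is known [GPS].

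For the passage time, both questions have to our knowledge remained open. The closest results are the following.

* Building on [Ch], Ganguly and Hammond [GH] identified $n^{-1/3}$ as the time at which geodesics of the Brownian model lose their overlap. A related transition for general lattice models is in [ADS].
* Ahlberg, Hillairet and Toropova [AHT] proved, for geometric weights, that passage times decorrelate after any fixed positive time.
* Bhatia studied whether bigeodesics appear at exceptional times [Bh1]. For the Brownian model he proved stability of passage times [Bh2] and obtained non-trivial limiting dynamics at the critical time scale [Bh3].

These works do not give decorrelation of tail events, which is what the two questions require.

Our approach comes from random matrix theory. Bao and Cipolloni [BC] computed the second-order terms of the numerical radii of a non-Hermitian matrix by viewing them as extremes of a stationary process with Tracy–Widom marginals. Their key idea is to prove a correlation-decorrelation transition *inside the tail*, and then to count effectively independent samples. We carry out this plan for last passage percolation.

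### 1.1. Main Results

**Theorem 1.1.** *There is a constant $C$ such that, with probability tending to one,*
$$\max_{s\in[0,1]}T_n(s)=4n+n^{1/3}(\log n)^{2/3}\Big(1+O\Big(\frac{(\log\log n)^C}{\log n}\Big)\Big),$$
$$\min_{s\in[0,1]}T_n(s)=4n-4(n\log n)^{1/3}\Big(1+O\Big(\frac{(\log\log n)^C}{\log n}\Big)\Big).$$

Both errors are $o(n^{1/3})$, so the extremes are deterministic on the scale on which $T_n$ fluctuates. To describe the exceptional times, set
$$U_n^+(s)=\frac{T_n(s)-4n}{n^{1/3}(\log n)^{2/3}},\qquad U_n^-(s)=\frac{4n-T_n(s)}{4(n\log n)^{1/3}},$$
$$\mathcal T^\pm(a)=\Big\{s\in[0,1]:\limsup_{n\to\infty}U_n^\pm(s)\ge a\Big\}.$$

**Theorem 1.2.** *For each $a\in(0,1]$, almost surely the sets $\mathcal T^\pm(a)$ are nonempty and*
$$\dim_H\mathcal T^+(a)=1-a^{3/2},\qquad \dim_H\mathcal T^-(a)=1-a^3.$$
*For $a>1$ they are almost surely empty.*

The mechanism is not specific to the tails of $T_n$. Fix $B\ge1$ and take $p\le(\log n)^B$ pairs $u_r\le v_r$ in $[0,n]^2$. Assume that these points lie within $(\log n)^Bn^{2/3}$ of the diagonal and that $\|v_r-u_r\|_1\ge n(\log n)^{-B}$. Put
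$$X(s)=n^{-1/3}\big(T_s(u_r,v_r)\big)_{r\le p}.$$
For a closed set $A\subset\mathbb R^p$, let $q(A)=\mathbb P(X(0)\in A)$, and let $A^\eta$ be the closed $\eta$-neighbourhood of $A$ in the supremum norm.

**Theorem 1.3.** *Let $\eta=(\log n)^{-B}$. There is $C=C(B)$ such that, with $L=\exp((\log\log n)^C)$ and uniformly in $A$,*
$$\mathbb P\big(X(s)\in A\text{ for some }s\in[0,1]\big)\le Ln^{1/3}q(A^\eta)+o(1),$$
$$\mathbb P\big(X(s)\notin A^\eta\text{ for all }s\in[0,1]\big)\le\frac{L}{n^{1/3}q(A)}+o(1).$$

*Remark 1.4.* The set $A$ may depend on $n$, and it need not be monotone or convex. No formula for $q(A)$ enters the proof.

### 1.2. Proof Strategy

As in [BC], we treat short and long times separately. On an interval of length $n^{-1/3}$, reversibility shows that a rare event is hardly more likely to be visited than to hold at a single time. For slightly longer times we show that its occurrences are nearly independent, with a small *relative* error.

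In [BC] the second statement comes from Dyson Brownian motion. That tool is unavailable here, because the Wishart identity describes only one time. We replace it by three steps.

1. We bound the volume shared by the near-geodesics at two times.
2. We deduce that the spectral sample of a passage time branches on many scales. This decorrelates typical fluctuations, but with an error far larger than the probabilities of interest.
3. We apply this weak bound to local events in thin strips, which hardly affect the rare event. The covariance of a rare event is then at most a small multiple of the joint probability of a slightly larger one. Iterating gives the relative bound.

Several ingredients are borrowed. The spectral sample and its clustering are central to [GPS]. The first step uses the link between covariance and overlap from [Ch, ADS], in the way that pivotal points are used in [TV]. Conditioning on a geodesic and applying Harris's inequality to a barrier is a familiar device; see [BSS, BGZ, GH]. Inequality (5.3) is the discrete form of an inequality of Ledoux [Le].

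### 1.3. Notations

A factor $L=L_n$ is *tame* if $1\le L\le\exp((\log\log n)^C)$ for some constant $C$. If $L$ is tame, then so is $\exp((\log L)^{C'})$. We write $f\prec g$, or $g\succ f$, if $f\le Lg$ for a tame $L$. This factor may depend on constants and tame factors in the hypotheses. It never depends on the sets $A$, the sites, the scales, or the parameters $t$ and $K$ below.

A quantity is *negligible*, written $O(n^{-\infty})$, if it is $O(n^{-D})$ for every $D$. We take $n$ large and omit integer parts.

Let $\omega^t$ be obtained from $\omega$ by resampling each weight with probability $t$. We call $(\omega,\omega^t)$ a *$t$-pair*, and a superscript $t$ means evaluation in $\omega^t$. Thus $(\omega(0),\omega(s))$ is a $t$-pair with $t=1-e^{-s}$.

### 1.4. Outline

Section 2 derives Theorems 1.1 and 1.3 from the two regimes of the transition. These are established in Sections 3 and 4, with two geometric lemmas postponed to Section 5. Section 6 proves Theorem 1.2, and Section 7 lists what remains open.

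## 2. Proof of Theorems 1.1 and 1.3

In the next two propositions, $X$ is as in Theorem 1.3 and $\eta^{-1}$ is any tame factor.

**Proposition 2.1 (Correlation Regime).** *For every closed $A$ and every interval $I$ of length at most $n^{-1/3}$,*
$$\mathbb P\big(X(s)\in A\text{ for some }s\in I\big)\prec q(A^\eta)+O(n^{-\infty}).$$

**Proposition 2.2 (Decorrelation Regime).** *There is a tame $L_*$ such that, for every closed $A$ and $|s-s'|\ge L_*n^{-1/3}$,*
$$q(A)^2\le\mathbb P\big(X(s)\in A,\ X(s')\in A\big)\le\Big(1+\frac1{\log n}\Big)q(A^\eta)^2+O(n^{-\infty}).$$

We also need the one-time tails. Put $\beta_+(a)=a^{3/2}$ and $\beta_-(a)=a^3$.

**Proposition 2.3.** *Uniformly for $a$ in compact subsets of $(0,5/4]$,*
$$\mathbb P\big(U_n^\pm(0)\ge a\big)=n^{-\beta_\pm(a)/3}(\log n)^{O(1)}.$$

*Proof.* Let $\chi$ be the rescaled largest eigenvalue of the Wishart matrix. By [EK], its distribution function on $[0,\infty)$ is within $O(n^{-2/3})$ of that of $\mathrm{TW}_2$. The latter law has upper tail asymptotic to $(16\pi x^{3/2})^{-1}e^{-4x^{3/2}/3}$. The uniform expansion of the Laguerre gap probability in [DIK] gives
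$$\log\mathbb P(\chi\le-x)=-x^3/12+O(\log x),\qquad x_0\le x\le\log n.$$
Passing from $\chi$ to $\chi_n$, and between the normalizations of these papers, shifts $x$ by $O(n^{-1/3}\log^2n)$ outside a negligible event. Now substitute $x=2^{-4/3}a(\log n)^{2/3}$ and $x=2^{2/3}a(\log n)^{1/3}$, respectively. The error $O(n^{-2/3})$ is harmless because $\beta_+(5/4)<2$. ∎

**Lemma 2.4.** *There is a tame $L_*$ with the following property. If $\nu$ is a probability measure on $[0,1]$ and $q(A)\ge1/n$, then*
$$\mathbb P\big(\nu\{s:X(s)\in A^\eta\}=0\big)\le\frac{\nu\otimes\nu\{|s-s'|<L_*n^{-1/3}\}}{q(A)}+\frac C{\log n}.$$

*Proof.* Let $J=\log^2n$ and $A_j=A^{j\eta/J}$. Since $1/n\le q(A_0)\le q(A_J)\le1$, some $j<J$ satisfies
$$q(A_{j+1})\le n^{1/J}q(A_j)\le(1+2/\log n)\,q(A_j).$$
Let $Z=\nu\{s:X(s)\in A_j\}$, so that $\mathbb EZ=q(A_j)$. Apply Proposition 2.2 with $\eta/J$ in place of $\eta$. It gives
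$$\operatorname{Var}Z\le\nu\otimes\nu\{|s-s'|<L_*n^{-1/3}\}\,q(A_j)+\frac C{\log n}q(A_j)^2.$$
Chebyshev's inequality finishes the proof. ∎

*Proof of Theorem 1.3.* For the first bound, cover $[0,1]$ by $n^{1/3}$ intervals and use Proposition 2.1. The second bound is trivial if $q(A)<1/n$. Otherwise it is Lemma 2.4 for Lebesgue measure. ∎

*Proof of Theorem 1.1.* Use Theorem 1.3 with $p=B=1$ and the half-line $A$ that corresponds to $\{U_n^\pm\ge a\}$. Replacing $A$ by $A^\eta$ lowers $a$ by at most $1/\log n$. Let $\varepsilon_n=(\log\log n)^{C'}/\log n$, with $C'$ large.

If $a=1+\varepsilon_n$, Proposition 2.3 gives $Ln^{1/3}q(A^\eta)\to0$. If $a=1-\varepsilon_n$, it gives $n^{1/3}q(A)/L\to\infty$. Hence $|\max_sU_n^\pm(s)-1|\le2\varepsilon_n$ with probability tending to one. ∎

## 3. Correlation Regime: Proof of Proposition 2.1

Let $I=[0,\tau]$ and $\Phi=(1-2\operatorname{dist}(X,A)/\eta)_+$. Write $\Phi^{(z)}$ for the value of $\Phi$ after $\omega_z$ is replaced by an independent copy $\omega'_z$. By symmetry, the Dirichlet form of $\Phi$ is
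$$\mathcal E=\sum_z\mathbb E\big[(\Phi-\Phi^{(z)})^2\,\mathbf 1(\omega_z'<\omega_z)\big].$$
Lowering $\omega_z$ has no effect unless $z$ lies on one of the $p$ geodesics, which contain at most $2np$ weighted sites. Outside a negligible event, all weights in $[0,n]^2$ are at most $\log^2n$. Then lowering one of them changes $\Phi$ by $\prec n^{-1/3}$, and only if $X\in A^\eta$. Therefore
$$\mathcal E\prec n^{1/3}q(A^\eta)+O(n^{-\infty}).$$

Let $\mathcal L$ be the generator, and let $M_s=\Phi(s)-\Phi(0)-\int_0^s\mathcal L\Phi(r)\,dr$. Let $\widehat M$ be the same martingale for the process reversed from time $\tau$. By reversibility, $\mathbb EM_\tau^2=\mathbb E\widehat M_\tau^2=2\tau\mathcal E$. Away from the jump times we have the Lyons–Zheng identity [LZ]
$$\Phi(s)-\Phi(0)=\tfrac12\big(M_s+\widehat M_{\tau-s}-\widehat M_\tau\big).$$
Doob's inequality gives
$$\mathbb E\sup_{s\in I}\Phi(s)^2\le2\mathbb E\Phi^2+C\tau\mathcal E\prec q(A^\eta)+O(n^{-\infty}).$$
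Since $\Phi=1$ when $X\in A$, the proposition follows. ∎

## 4. Decorrelation Regime: Proof of Proposition 2.2

### 4.1. Static estimates

A site $z=(z_1,z_2)$ has *level* $z_1+z_2$ and *position* $z_1-z_2$. A pair $u\le v$ has *height* $k$, the difference of the levels, and *displacement* $y$, the difference of the positions. The *distance* between two sites is
$$d=\max\big(|\text{level difference}|^{1/3},\ |\text{position difference}|^{1/2}\big).$$
A *strip* consists of all sites whose level lies in a given interval.

From now on each site contributes $\omega_z-2$ to the weight of a path. This only translates $X$. With $\mu(u,v)=\sqrt{k^2-y^2}-k$, we use three known results.

**(S1)** If $|y|\le0.99k$, then $\mathbb P(|T-\mu|\ge rk^{1/3})\le Ce^{-cr}$ [LR, Theorem 2]. If $|y|\le k/2$, the same bound holds for the upper tail of $\max(T-\mu)$, where each endpoint ranges over a segment of length $k^{2/3}$ on its level [BGZ, Theorem 4.2].

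**(S2)** If $|y|\le k/2$, $k$ is large and $r_0\le r\le k^{1/10}$, then
$$\mathbb P(T\ge\mu+rk^{1/3})\ge e^{-Cr^{3/2}},\qquad\mathbb P(T\le\mu-rk^{1/3})\ge e^{-Cr^3}.$$
See [BBBK, Theorems 1.3 and 1.5].

**(S3)** Let $N_0\le N\le k^{0.005}$. Take two segments of length $N^{1/32}k^{2/3}$, lying $k$ levels apart and centred at the same position. Except with probability $C\exp(-cN^{1/128})$, the geodesics between them have at most $N$ distinct restrictions to the middle third of the levels. See [BHS, Theorem 3.10] and [BBB, Proposition 1.6].

Let $\rho=\log^2n$. We call a configuration *regular* if all pairs in $[-n^2,n^2]^2$ satisfy
$$T\le-\frac{y^2}{2k}+\rho k^{1/3},\qquad\text{and}\qquad T\ge-\frac{y^2}{2k}-\rho k^{1/3}\ \text{ if }|y|\le k^{5/6}.\tag{4.1}$$
All sites below lie in this box. In a regular configuration the relevant weights are smaller than $2\rho$.

By (S1) and a union bound, regularity fails with negligible probability. For $|y|>0.99k$, one compares with a pair that differs by $(k,\lceil0.01k\rceil)$ in the original coordinates. Its uncentred passage time is about $1.21k$, well below the required $1.5k$.

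A *scale* is a number $w$ with $n^{1/6}\le w\prec n^{1/3}$. A pair $(u,v)$ is *admissible* if its height $h$ lies in $[n^{1/2},2n]$ and its displacement is $\prec h^{2/3}$ in absolute value. The *deficit* of a path from $u$ to $v$ is $T(u,v)$ minus its weight. A subpath has no larger deficit. Set
$$\delta_{u,v}(z)=\min_\gamma\big[\operatorname{deficit}(\gamma)+d(z,\gamma)\big],$$
where $\gamma$ runs over the paths from $u$ to $v$.

**Lemma 4.1.** *Let $\omega$ be regular, let $(u,v)$ be admissible of height $h$, and let $1\le w\prec h^{1/3}$. Let $\gamma$ be a path from $u$ to $v$ with deficit $\prec w$. In (b) and (c), assume that $w$ is a scale.*

*(a) Two sites of $\gamma$ whose levels differ by $\prec w^3$ are at distance $\prec w$.*

*(b) Let $\tilde\omega$ be regular and equal to $\omega$ outside a strip of height $\prec w^3$. Then $|T(u,v)-\tilde T(u,v)|\prec w$. Moreover, some path with $\tilde\omega$-deficit $\prec w$ stays within distance $\prec w$ of $\gamma$ at every level.*

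*(c) Let $h\ge8w^3$, and let $z$ be a site on the middle level with $d(z,\gamma)\le w$. Let $u',v'$ lie on the levels of $u,v$, within distance $w$ of them. Then $T(u',v')-T(u',z)-T(z,v')\prec w$.*

*Proof.* (a) Put $k=\min(h,w^3)$. Choose a tame $L\ge\rho$ such that the deficit is at most $Lk^{1/3}$ and the displacement is at most $Lh^{2/3}$. If $k\le(C_0L)^6$, with $C_0$ a large constant, the claim is trivial.

Otherwise take two sites of $\gamma$ with height $j\ge k$ and absolute slope at most $j^{-1/6}$. Suppose that an intermediate site of $\gamma$ differs in position by $e$ from their chord. Three applications of (4.1) give $2e^2/j\le4Lj^{1/3}$. Hence any intermediate pair of height at least $j/3$ has slope within $C\sqrt L\,j^{-1/3}$ of the slope of the chord.

Start from $(u,v)$ and halve the height repeatedly. The errors form a geometric series, so the slopes at height $j\ge k$ are at most $CLj^{-1/3}\le j^{-1/6}$. Thus $\gamma$ moves by at most $CLk^{2/3}$ over any $k$ consecutive levels. This proves (a).

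(b) Intersect the strip with the levels of $\gamma$, and enlarge it to height at least $k$. Replace the part of $\gamma$ in it by the $\tilde\omega$-geodesic with the same ends. By (a), the two parts are at distance $\prec w$. By (4.1), the weight drops by $\prec w$. Applying this to the geodesics of $\omega$ and of $\tilde\omega$ gives $|T-\tilde T|\prec w$. The bound on the new deficit follows.

(c) Modify $\gamma$ on the $w^3$ levels next to each end and on each side of $z$, inserting geodesics that lead to $u'$, $z$ and $v'$. By (a) and (4.1) this costs $\prec w$. Hence $T(u,v)-T(u',z)-T(z,v')\prec w$. Modifying the ends of the geodesic from $u'$ to $v'$ in the same way gives $T(u',v')-T(u,v)\prec w$. ∎

Let $z$ be a site on level $i$, and let $w\le W\le n^{1/3}$ be scales. The two *windows* consist of the sites on levels $i\pm W^3$ whose position is within $L_YW^2$ of that of $z$. Here $L_Y$ is tame. Define the *arm event*
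$$Y_z(w,W)=\{\delta_{u,v}(z)\le w\text{ for some }u,v\text{ in the two windows}\}.$$
It depends only on the weights between these levels. Suppose that an admissible pair $(u,v)$ spans these levels and that $\omega$ is regular. By Lemma 4.1(a), for $L_Y$ large enough,
$$\delta_{u,v}(z)\le w\quad\Longrightarrow\quad Y_z(w,W).\tag{4.2}$$
In each application we choose $L_Y$ so that (4.2) holds for the pairs at hand. The next two lemmas are proved in Section 5.

**Lemma 4.2.** *For every tame $L_Y$, we have $\mathbb P(Y_z(w,W))\prec(w/W)^2$.*

**Lemma 4.3.** *Let $(u,v)$ be admissible of height $h$, let $w\prec h^{1/3}$ be a scale, and let $t\ge1/w$. Then*
$$\sum_z\mathbb P\big(\delta_{u,v}(z)\le w,\ \delta^t_{u,v}(z)\le w\big)\prec w^3h^{2/3}.$$

### 4.2. The spectral measure

Let $\Phi=\sum_S\Phi_S$ be the Efron–Stein decomposition of a function of finitely many weights. Suppose that $\omega'$ is obtained from $\omega$ by resampling each site $z$ with probability $t_z$. Then
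$$\mathbb E[\Phi(\omega)\Psi(\omega')]=\sum_S\mathbb E[\Phi_S\Psi_S]\prod_{z\in S}(1-t_z).\tag{4.3}$$
This bilinear form is positive semidefinite, and for $\Psi=\Phi$ it decreases in each $t_z$. Define a measure on sets of sites by
$$\mathbb Q(S)=\mathbb E[\Phi_S^2]\prod_{z\in S}(1-t_z).$$
Then $\operatorname{Cov}(\Phi(\omega),\Phi(\omega'))=\mathbb Q(S\ne\emptyset)$.

We take $\Phi=\varphi(\mathbf T)$, where $\mathbf T$ lists the passage times of $p\le n$ admissible pairs. The function $\varphi$ is $1$-Lipschitz for the $\ell^1$ norm and vanishes outside a set $G\subset\mathbb R^p$, possibly all of $\mathbb R^p$. We write $\delta_r$ for the function $\delta$ of the $r$-th pair, and primes for evaluation in $\omega'$. A *$w$-block* is a cell of a fixed grid with cells of $w^3$ levels and $w^2$ positions.

**Lemma 4.4.** *Let $w$ be a scale such that all the heights are $\succ w^3$. There is a tame $L$ for which the following holds with*
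$$\mathcal N=\{\operatorname{dist}(\mathbf T,G)\le Lw,\ \operatorname{dist}(\mathbf T',G)\le Lw\}.$$
*If $b$ is a strip of height $\prec w^3$, then*
$$\mathbb Q(S\cap b\ne\emptyset)\prec p^2w^2\,\mathbb P(\mathcal N)+O(n^{-\infty}).\tag{4.4}$$
*If $b$ is a $w$-block, then*
$$\mathbb Q(S\cap b\ne\emptyset)\prec w^{-3}\sum_{z\in b}\sum_{r,r'}\mathbb P\big(\delta_r(z)\le Lw,\ \delta'_{r'}(z)\le Lw,\ \mathcal N\big)+O(n^{-\infty}).\tag{4.5}$$

*Proof.* Obtain $(\tilde\omega,\tilde\omega')$ by replacing the pair $(\omega,\omega')$ in $b$ by an independent copy. By (4.3),
$$\mathbb Q(S\cap b\ne\emptyset)=\tfrac12\,\mathbb E\big[(\Phi(\omega)-\Phi(\tilde\omega))(\Phi(\omega')-\Phi(\tilde\omega'))\big].$$
Passage times have polynomially bounded moments, so we may assume that all four configurations are regular. By Lemma 4.1(b), each passage time changes by $\prec w$. The product therefore vanishes outside $\mathcal N$, and (4.4) follows.

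The $r$-th passage time changes only if its old or its new geodesic meets $b$. If $b$ is a block, Lemma 4.1(b) then gives $\delta_r(z)\prec w$ for every $z\in b$. Averaging over the sites of $b$, whose number is of order $w^5$, gives (4.5). ∎

If $\mathcal N$ is dropped, positive semidefiniteness bounds the sum over $r,r'$ in (4.5) by $p$ times its diagonal part.

### 4.3. Typical fluctuations

**Lemma 4.5.** *Suppose that all the heights are at most $h\le2n$ and are $\succ h$. Let $K\ge2$ and $J=\lceil\log_2K\rceil$. If $w_0=h^{1/3}K^{-J-1}$ is a scale and $t\ge1/w_0$, then*
$$\operatorname{Cov}(\Phi,\Phi^t)\prec p^3h^{2/3}/K.$$

*Proof.* By (S1), $\operatorname{Var}\Phi\le Cp^2h^{2/3}$. We may therefore assume that $K$ is much larger than the tame factors below. Put $w_j=K^jw_0$ and $\ell_j=w_j^3$. Let $\Sigma$ be the set of levels occupied by a nonempty set $S$. We claim that at least one of the following holds.

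1. $\Sigma$ comes within $\ell_J$ of the level of one of the $2p$ endpoints.
2. $S$ meets at least $K$ different $w_0$-blocks.
3. Case 1 fails, and for some $j<J$ and $i\in\Sigma$, no $i'\in\Sigma$ satisfies $\ell_j\le|i-i'|\le\ell_{j+1}/8$.

Indeed, suppose that cases 1 and 3 fail. Given an $\ell_{j+1}$-separated subset of $\Sigma$, add to each of its points a partner at distance between $\ell_j$ and $\ell_{j+1}/8$. The result is $\ell_j$-separated and twice as large. Starting from a single point at $j=J-1$, we reach $2^J\ge K$ points that are $\ell_0$-separated. This is case 2.

*Case 1.* By (4.4), its $\mathbb Q$-mass is $\prec p^3w_J^2=p^3h^{2/3}K^{-2}$.

*Case 2.* By (4.5) and Lemma 4.3, the sum of $\mathbb Q(S\cap b\ne\emptyset)$ over all $w_0$-blocks is $\prec p^2h^{2/3}$. By Markov's inequality, this case has mass $\prec p^2h^{2/3}/K$.

*Case 3.* Fix $j$. For a $w_j$-block $b$, let $D_0\subset D$ be the strips of levels within $2\ell_j$ and $\ell_{j+1}/9$, respectively, of its bottom level. In this case $S$ meets some such block $b$ and avoids $D\setminus D_0$, and $D$ contains no endpoint.

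The mass of these sets $S$ equals $\mathbb Q(S\cap b\ne\emptyset)$ computed with $t_z=1$ on $D\setminus D_0$ and $t_z=t$ elsewhere. Let $(\omega,\omega')$ be the corresponding pair. In view of (4.5), we fix $r$ and $z\in b$ and consider the event
$$E=\{\delta_r(z)\le Lw_j,\ \delta_r'(z)\le Lw_j\}.$$
It is empty unless the $r$-th pair spans $D$.

We make two modifications, using independent fresh weights. Obtain $\hat\omega$ and $\hat\omega'$ by resampling $D_0$ independently in the two configurations. Obtain $(\check\omega,\check\omega')$ by putting a fresh $t$-pair in $D$. By Lemma 4.1(b) and (4.2), there is a tame $L'$ such that $E$ implies the following, outside a negligible event:

* $Y_z(L'w_j,w_{j+1}/3)$ holds in $\hat\omega$;
* the same event holds in $\hat\omega'$;
* $\delta_r(z)\le L'w_{j+1}$ holds in both $\check\omega$ and $\check\omega'$.

These three events are independent. The first two depend only on $D$, where $\hat\omega$ and $\hat\omega'$ are independent, and the third uses none of those weights. Also, $(\check\omega,\check\omega')$ is a $t$-pair. Lemma 4.2 gives
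$$\mathbb P(E)\prec K^{-4}\,\mathbb P\big(\delta_r(z)\le L'w_{j+1},\ \delta_r^t(z)\le L'w_{j+1}\big)+O(n^{-\infty}).$$
Summing over $z$ and $b$ with Lemma 4.3, we find that the index $j$ contributes
$$\prec p^2w_j^{-3}K^{-4}w_{j+1}^3h^{2/3}=p^2h^{2/3}/K.$$
Since $J\prec1$, the lemma follows. ∎

### 4.4. Rare events

*Proof of Proposition 2.2.* The lower bound follows from (4.3). For the upper bound, let $K$ be a large tame factor, to be chosen last, and put
$$W=n^{1/3}/K,\qquad w=W/K^5.$$
Let $L$ be the factor of Lemma 4.4 for the pairs that define $X$, and write $Y_z=Y_z(Lw,W)$.

**Step 1: arm events decorrelate.** We claim that there is a tame $L_*$, depending on $K$, such that
$$\mathbb P(Y_z\cap Y_z^t)\prec K^{-20}\qquad\text{for }t\ge\tfrac12L_*n^{-1/3}.\tag{4.6}$$
Place a grid of spacing $w^2$ in each window, and let
$$\Delta=\min_{u,v\text{ in the grids}}\big[T(u,v)-T(u,z)-T(z,v)\big].$$
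This is a $1$-Lipschitz function of $\prec K^{20}$ passage times of admissible pairs. Their heights are $W^3$ or $2W^3$. By Lemma 4.1(c), there is a tame $L_1$ such that $\Delta\le L_1w$ whenever $\omega$ is regular and $Y_z$ holds.

Let $\Psi=\min\{1,(2-\Delta/(L_1w))_+\}$. If $\Psi>0$, then $Y_z(2L_1w,W)$ holds. Hence $\mathbb E\Psi\prec K^{-10}$ by Lemma 4.2. Lemma 4.5, with $K^{90}$ in place of $K$, gives
$$\operatorname{Cov}(\Psi,\Psi^t)\prec w^{-2}K^{60}W^2K^{-90}=K^{-20}.$$
Its hypotheses hold once $tn^{1/3}\ge\exp(C\log^2K)$, and this factor is tame. This proves (4.6).

**Step 2: a self-improving inequality.** For such $t$, put $Q(A)=\mathbb P(X\in A,\ X^t\in A)$. Let $\Phi=(1-\operatorname{dist}(X,A)/\eta)_+$. Its Lipschitz constant as a function of the passage times is $\prec n^{-1/3}$, and $p\prec1$. We bound $\mathbb Q(S\ne\emptyset)$ by covering the relevant sites with strips and blocks.

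First take the strips of levels within $3W^3$ of an endpoint. For $K$ large, (4.4) shows that they contribute
$$\prec n^{-2/3}W^2Q(A^{2\eta})=K^{-2}Q(A^{2\eta}),$$
up to a negligible error.

Cover the remaining sites by $w$-blocks, and consider an event in (4.5). By Lemma 4.1(a), it is negligible except for $\prec n^{5/3}$ choices of $z$. By (4.2), it implies $Y_z\cap Y_z^t$ in regular configurations.

Now put a fresh $t$-pair in the strip on which $Y_z$ depends. By Lemma 4.1(b), this moves $X$ and $X^t$ by $\prec1/K$. On $\mathcal N$, both new vectors therefore lie in $A^{2\eta}$ if $K$ is large. The new vectors are independent of $Y_z\cap Y_z^t$. By (4.6), the blocks contribute
$$\prec n^{-2/3}\,w^{-3}\,n^{5/3}\,K^{-20}\,Q(A^{2\eta})=K^{-2}Q(A^{2\eta}),$$
again up to a negligible error.

The hidden factors do not depend on $K$. We can thus choose $K$ so that
$$\operatorname{Cov}(\Phi,\Phi^t)\le\theta\,Q(A^{2\eta})+O(n^{-\infty}),\qquad\theta=\frac1{2\log n}.$$
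Since $Q(A)\le\mathbb E[\Phi\Phi^t]$ and $\mathbb E\Phi\le q(A^\eta)$, every closed $A$ satisfies
$$Q(A)\le q(A^\eta)^2+\theta\,Q(A^{2\eta})+O(n^{-\infty}).\tag{4.7}$$

**Step 3: iteration.** Let $J=\log n$. Use (4.7) with $\eta/(2J)$ in place of $\eta$, and apply it $J$ times. This gives
$$Q(A)\le\frac{q(A^\eta)^2}{1-\theta}+\theta^J+O(n^{-\infty}).$$
The term $\theta^J$ is negligible. Finally, $|s-s'|\ge L_*n^{-1/3}$ implies $t=1-e^{-|s-s'|}\ge\frac12L_*n^{-1/3}$. ∎

## 5. Near-Geodesics: Proof of Lemmas 4.2 and 4.3

### 5.1. Making a near-geodesic optimal

**Lemma 5.1.** *For every tame $L$ there is a tame $L'$ with the following property. Let $w$ be a scale and $z$ a site. Let $\mathcal A$ be a family of admissible pairs, each spanning all levels within $(L'w)^3$ of $z$. Define the events*

* *$E$: some pair in $\mathcal A$ has $\delta_{u,v}(z)\le w$;*
* *$F$: for some pair in $\mathcal A$, every path of deficit less than $Lw$ comes within distance $L'w$ of $z$.*

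*Then $\mathbb P(E\cap E^t)\prec\mathbb P(F\cap F^t)+O(n^{-\infty})$ for all $t\in[0,1]$.*

*Proof.* Let $\ell=((L+1)w)^3$. Consider $J=\log^2n$ consecutive strips of height $\ell$ above $z$. On $E\cap E^t$, choose paths $\gamma$ and $\gamma'$ that witness the two events. If the configurations are regular, Lemma 4.1(a) confines both paths, in these strips, to positions within $L_1\ell^{2/3}$ of $z$. Here $L_1\ge\rho$ is tame.

Let $\xi_j$ be the maximum of $\ell^{-1/3}(T-\mu)$ over both configurations and over all pairs that cross strip $j$ with ends in this range of positions. The $\xi_j$ are independent. By (S1),
$$\mathbb P(\xi_j>\xi)\le CL_1^2e^{-c\xi}\le\tfrac12\qquad\text{for }\xi=C'\log L_1.$$
So some $\xi_j$ is at most $\xi$, outside a negligible event.

Let $b_j$ be the part of strip $j$ with positions within $L_2\ell^{2/3}$ of $z$. We take $L_2$ tame and so large that, in regular configurations, the geodesics of the pairs above stay in $b_j$. Pick $j$ uniformly at random and put a fresh $t$-pair in $b_j$. This preserves the law of $(\omega,\omega^t)$.

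Condition on the old configurations and on $j$, and suppose that $\xi_j\le\xi$. Consider the event that the fresh weights contain a path in $b_j$, joining the entry and exit points of $\gamma$, of weight at least $\mu+(\xi+1)\ell^{1/3}$. By (S2), its probability is at least $e^{-C\xi^{3/2}}-O(n^{-\infty})\succ1$. The same holds for $\gamma'$ in the second configuration.

Both events are increasing. Condition further on the set of sites at which the two fresh copies agree, which does not change the probability of either event. Harris's inequality shows that they occur together with probability $\succ1$.

When they do, each of the two passage times has grown by at least $\ell^{1/3}-w=Lw$. Paths that avoid $b_j$ have kept their weight, so their deficit is now at least $Lw$. Thus $F$ holds in both new configurations, for a suitable tame $L'$. The choice of $j$ costs a factor $J\prec1$. ∎

*Proof of Lemma 4.2.* Use Lemma 5.1 with $t=0$, $L=1$ and the pairs joining the two windows. If $W\le L'w$ there is nothing to prove. Otherwise, Lemma 4.1(a) shows that it suffices to bound the probability that some geodesic between the windows crosses the level of $z$ within $L''w^2$ of $z$. Here $L''$ is tame.

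Translate this event along the level of $z$, by amounts at most $W^2$, so that the target intervals are disjoint. There are $\succ(W/w)^2$ translates, all with the same probability. Apply (S3) to windows twice as long, with $N$ a large tame factor. Outside a negligible event, at most $N$ of the translates occur. Hence each has probability $\prec(w/W)^2$. ∎

### 5.2. Stability of a crossing path

**Lemma 5.2.** *Consider a strip of height $m=w^3\le2n$, where $w$ is a scale. Let $f$ and $g$ be real functions on nonempty sets of sites on its bottom and top levels, with all positions within $\prec w^2$ of each other. Let $\gamma$ be the crossing path between these sets that maximizes*
$$f(\text{first site})+\text{weight}+g(\text{last site}).$$
*Then, uniformly in $f$ and $g$, every level $i$ in the middle third satisfies*
$$\mathbb P\big(\gamma(i)\ne\gamma^t(i)\big)\prec(tw)^{1/2}.$$

*Proof.* In this proof, deficits include $f$ and $g$. For dyadic $k\le m+1$, consider the paths that differ from $\gamma$ exactly on one interval of levels, which contains $i$ and has between $k$ and $2k-1$ elements. We call them *$k$-detours*. Let $G_k$ be their smallest deficit.

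**Step 1: near ties are rare.** We show that
$$\mathbb P(G_k<2\rho)\prec k^{-1/3}.\tag{5.1}$$
Let $\mathcal F$ be generated by $\gamma$ and the weights on $\gamma$. A detour leaves $\gamma$ at a site $u$ and rejoins it at a site $v$. If its interval reaches the bottom or the top level, we take for $u$ or $v$ its own end, and then $2k\ge m/3$.

The deficit of the detour is $H(u,v)$ minus the sum of its centred weights off $\gamma$, where $H(u,v)$ is $\mathcal F$-measurable. The geodesic from $u$ to $v$ does not improve on $\gamma$, so $H(u,v)\ge T(u,v)-\omega_v$.

By Lemma 4.1(a) and (4.1), there is a tame $L\ge\rho$ such that the following holds in regular configurations for all $k\ge L^{20}$:

> $(*)$ For every $k$-detour, the positions of $u$ and $v$ are within $Lk^{2/3}$ of that of $\gamma(i)$, and $H(u,v)\ge-Lk^{1/3}$.

For $k<L^{20}$, (5.1) is trivial. The event $(*)$ belongs to $\mathcal F$. We condition on $\mathcal F$ and assume $(*)$.

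Let $R$ be the box of sites within $2k+1$ levels and $Lk^{2/3}$ positions of $\gamma(i)$. In an unconditioned configuration, let $\mathcal B$ be the event that $T(u,v)\le-3Lk^{1/3}$ for all pairs in $R$ of height at least $k-1$. We claim that
$$\mathbb P(\mathcal B)\ge\exp(-L^C).\tag{5.2}$$

Divide $R$ into cells of height $\ell=kL^{-9}$ and width $\ell^{2/3}$. Fix two cells that contain such a pair. Let $o$ lie $2\ell$ levels below the centre of the first, and $o'$ lie $2\ell$ levels above the centre of the second. For $u,v$ in these cells,
$$T(o,o')\ge T(o,u)+T(u,v)+T(v,o').$$
By (S2), $T(o,o')\le-5Lk^{1/3}$ with probability at least $e^{-CL^3}$. By (S1), all the $T(o,u)$ and $T(v,o')$ exceed $-Lk^{1/3}=-L^4\ell^{1/3}$, except with probability $Ck^2e^{-cL^4}$. So the required bound holds for this pair of cells with probability at least $\frac12e^{-CL^3}$. There are at most $L^C$ pairs of cells, and Harris's inequality gives (5.2).

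Given $\mathcal F$, the weights off $\gamma$ are independent exponentials conditioned on the optimality of $\gamma$. This condition defines a set that is both decreasing and convex. Put $\psi(x)=\mathbb P(G_k\ge x\mid\mathcal F)$.

If $\mathcal B$ holds after the weights on $\gamma$ are set to zero, then $(*)$ gives $G_k\ge2Lk^{1/3}-2\ge k^{1/3}$. This event is decreasing and has unconditioned probability at least $\mathbb P(\mathcal B)$. Harris's inequality therefore gives $\psi(k^{1/3})\ge\exp(-L^C)$.

Moreover, $G_k$ is a concave function of the weights off $\gamma$, whose conditional density is log-concave. By Prékopa's theorem, $\psi$ is log-concave. Since $\psi(0)=1$,
$$\psi(2\rho)\ge\psi(k^{1/3})^{2\rho k^{-1/3}}\ge1-2\rho L^Ck^{-1/3}.$$
This proves (5.1).

**Step 2: counting pivotal sites.** Let $\omega'$ be an independent configuration. Call a site $z$ *pivotal* if replacing $\omega_z$ by $\omega'_z$ changes $\gamma(i)$.

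The old and new paths then differ on a single interval of levels, which contains the level of $z$. Indeed, on any other such interval, exchanging the two pieces would improve one of the paths. Let $N_k$ count the pivotal sites for which the new path is a $k$-detour.

The deficit of the new path in $\omega$ is at most $\max(\omega_z,\omega_z')$. Hence (5.1) gives $\mathbb P(N_k>0)\prec k^{-1/3}$. By the symmetry between $\omega_z$ and $\omega'_z$, the mean of $N_k$ is twice the mean number of such sites with $\omega_z'<\omega_z$. These sites lie on $\gamma$, within $2k$ levels of $i$. Thus $\mathbb EN_k\prec k^{2/3}$.

By the Cauchy–Schwarz inequality, the total number $N$ of pivotal sites satisfies
$$\mathbb E\sqrt N\le\sum_k\big(\mathbb P(N_k>0)\,\mathbb EN_k\big)^{1/2}\prec m^{1/6}=w^{1/2}.$$

**Step 3: from pivotal sites to stability.** We may assume that $t\le1/4$. Let $F$ be a $\pm1$-valued function of independent uniform signs $\sigma$, with $N_F(\sigma)$ pivotal coordinates. Let $\sigma^t$ be obtained by flipping each sign with probability $t$. Then
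$$\mathbb P\big(F(\sigma)\ne F(\sigma^t)\big)\le C\sqrt t\ \mathbb E\sqrt{N_F}.\tag{5.3}$$
To see this, let $P_r$ be the noise operator with correlation $e^{-r}$, let $D_j$ be the discrete partial derivative, and let $e^{-s}=1-2t$. Twice the left side equals
$$\int_0^s\mathbb E\sum_jD_jF\,D_jP_rF\,dr.$$
We have $\sum_j(D_jF)^2=N_F$. Bessel's inequality for the noised coordinates gives $\sum_j(D_jP_rF)^2\le(e^{2r}-1)^{-1}$. The Cauchy–Schwarz inequality now yields (5.3).

Condition on two independent configurations, and let the signs choose between them at each site. Flipping the signs then produces a $t$-pair. Colour the sites of level $i$ by independent uniform signs, and let $F$ be the colour of $\gamma(i)$. Averaging (5.3) gives
$$\mathbb P\big(\gamma(i)\ne\gamma^t(i)\big)\le2C\sqrt t\ \mathbb E\sqrt N\prec(tw)^{1/2}.\qquad∎$$

### 5.3. The shared volume

*Proof of Lemma 4.3.* Let $\Gamma$ be the geodesic from $u$ to $v$ without its first site. Put $T=T(u,v)$ and $O(t)=\mathbb E|\Gamma\cap\Gamma^t|$. We first recall why
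$$t\,O(t)\le\operatorname{Var}T\le Ch^{2/3}.\tag{5.4}$$
As a function of one weight $\omega_z$, the passage time is a constant plus $(\omega_z-\theta)_+$. Here $\theta\ge0$ depends on the other weights, and $z\in\Gamma$ when $\omega_z>\theta$. The contribution of $z$ to $-\frac d{dt}\mathbb E[TT^t]$ is the mean of
$$\operatorname{Cov}_\xi\big((\xi-\theta)_+,(\xi-\theta^t)_+\big),$$
where $\xi$ is an independent exponential variable. For $\theta\le\theta^t$ this equals
$$e^{-\theta^t}(2+\theta^t-\theta-e^{-\theta})\ge e^{-\theta^t}.$$
The right side bounds the conditional probability that $z\in\Gamma\cap\Gamma^t$. Hence $-\frac d{dt}\mathbb E[TT^t]\ge O(t)$. By (4.3), $O$ is decreasing, and (5.4) follows.

By (4.3) again, it suffices to prove the lemma for $t=1/(L_2w)$, with a tame $L_2$ of our choice. Fix $z$, and let $D$ be the strip formed by the $w^3$ levels ending at $z$. Let $\tilde\Gamma$ be the geodesic after $D$ is resampled. By Lemma 4.1(b), in regular configurations $\tilde\Gamma$ stays within distance $Lw$ of a path whose $\omega$-deficit is less than $Lw$, for some tame $L$.

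Apply Lemma 5.1 with this $L$ and $\mathcal A=\{(u,v)\}$. By Lemma 4.1(a), the sites within $(L'w)^3$ levels of an endpoint contribute $\prec w^5\prec w^3h^{2/3}$ to the sum. We may therefore assume that $z$ is between the endpoints and farther than this from both.

On $F$, outside a negligible event, $\tilde\Gamma$ stays within $L_1w^2$ of the position of $z$ while it crosses $D$. Here $L_1$ is tame, by Lemma 4.1(a). Let $\mathcal H$ be the event that this confinement has conditional probability at least $1-1/n$, given the weights outside $D$. Given those weights, $\tilde\Gamma$ is independent of $F$. Hence $F\setminus\mathcal H$ is negligible, and
$$\mathbb P\big(\delta(z)\le w,\ \delta^t(z)\le w\big)\prec\pi_z+O(n^{-\infty}),\qquad\pi_z:=\mathbb P(\mathcal H\cap\mathcal H^t).\tag{5.5}$$

Write $\omega=(\alpha,\zeta)$, where $\alpha$ denotes the weights outside $D$ and $\zeta$ those inside. For $\alpha\in\mathcal H$, let $\gamma_{\alpha,\zeta}$ be the best path from $u$ to $v$ that enters and leaves $D$ within $L_1w^2$ of the position of $z$. Its part in $D$ is of the form in Lemma 5.2, with $f=T(u,\cdot)$ and $g=T(\cdot,v)$.

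Fix a level $i$ in the middle third of $D$. By (S3), there is a tame $N$ such that, for a set of $\zeta$ of probability at least $1/2$, the site $\gamma_{\alpha,\zeta}(i)$ takes at most $N$ values as $\alpha$ varies.

Condition on such a $\zeta$, on the set of sites outside $D$ that are not resampled, and on their weights. Then $\alpha$ and $\alpha^t$ are independent and identically distributed. Applying the Cauchy–Schwarz inequality over the $N$ values and averaging, we get
$$\mathbb P\big(\mathcal H\cap\mathcal H^t,\ \gamma_{\alpha,\zeta}(i)=\gamma_{\alpha^t,\zeta}(i)\big)\ge\frac{\pi_z}{2N}.$$

Now replace $\zeta$ by $\zeta^t$ in the second path. By Lemma 5.2, applied conditionally on $(\alpha,\alpha^t)$, this loses at most $\pi_z/(4N)$ if $L_2$ is large. Requiring that $\Gamma$ and $\Gamma^t$ be confined loses at most $2\pi_z/n$, and then they coincide with the two paths. Thus, with probability at least $\pi_z/(8N)$, the geodesics share a site on level $i$ within $L_1w^2$ of the position of $z$.

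Sum over the $w^3/3$ levels $i$ and over $z$. Each site of $\Gamma\cap\Gamma^t$ is counted $\prec w^5$ times, so (5.4) gives
$$\sum_z\pi_z\prec w^2\,O(t)\prec w^3h^{2/3}.$$
Together with (5.5), this proves the lemma. ∎

## 6. Exceptional times

*Proof of Theorem 1.2.* We fix a sign and drop it from the notation.

**Upper bound.** Let $n_j=\lfloor\exp(j^{1/10})\rfloor$, so that $n_{j+1}-n_j\le Cn_j(\log n_j)^{-9}$ for large $j$. The weights in the regularity box are updated at a total rate that is polynomial in $n$. By stationarity, outside a negligible event $\omega(s)$ is regular for all $s\in[0,1]$.

Combine this with the Borel–Cantelli lemma, superadditivity and (4.1). Almost surely, for all large $j$, all $n_j\le n\le n_{j+1}$ and all $s\in[0,1]$, the uncentred passage times satisfy
$$T_{n_j}(s)-4n_j-n^{1/3}\le T_n(s)-4n\le T_{n_{j+1}}(s)-4n_{j+1}+n^{1/3}.$$
So the upper limit that defines $\mathcal T(a)$ may be taken along $(n_j)$.

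Fix $0<a'<\min(a,5/4)$. Divide $[0,1]$ into intervals of length $n_j^{-1/3}$, and mark those on which $U_{n_j}$ reaches $a'$. By Propositions 2.1 and 2.3, the mean number of marked intervals is at most $n_j^{(1-\beta(a'))/3+o(1)}$. Every point of $\mathcal T(a)$ lies in a marked interval for infinitely many $j$.

If $\kappa\ge0$ and $\kappa>1-\beta(a')$, then the sum of $|I|^\kappa$ over all marked intervals $I$ has finite mean. For $a\le1$, letting $a'\uparrow a$ gives $\dim_H\mathcal T(a)\le1-\beta(a)$. For $a>1$, take $a'>1$ and $\kappa=0$. Only finitely many intervals are then marked, so $\mathcal T(a)$ is empty.

**Lower bound.** Let $a<1$, and let $E\subset[0,1]$ be compact with $\dim_HE>\beta(a)$. By Frostman's lemma, $E$ carries a probability measure $\nu$ with $\nu(I)\le C|I|^\kappa$ for all intervals $I$, where $\kappa>\beta(a)$.

Let $I$ be an open interval with rational ends and $\nu(I)>0$. Apply Lemma 2.4 and Proposition 2.3 to $\nu(\cdot\mid I)$. For every fixed $m$, the set $\{s\in I:U_n(s)\ge a-1/m\}$ has positive $\nu$-measure with probability tending to one. Hence this almost surely happens for infinitely many $n$.

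Each $U_n$ is piecewise constant, and $\nu$ has no atoms. It follows that the open sets
$$\mathcal O_m=\bigcup_{n\ge m}\operatorname{int}\{s:U_n(s)\ge a-1/m\}$$
are almost surely dense in the support of $\nu$. By Baire's theorem, their intersection meets $E$. Therefore $\mathcal T(a)\cap E\ne\emptyset$ almost surely.

A jointly measurable random subset of $[0,1]$ that almost surely meets each fixed compact set of dimension greater than $\beta$ has dimension at least $1-\beta$ almost surely [KPX, Lemma 3.4]. This gives $\dim_H\mathcal T(a)\ge1-\beta(a)$.

Finally, taking $\nu$ to be Lebesgue measure shows that $\mathcal T(a)$ contains a dense $G_\delta$ set for each $a<1$. The same is then true of $\mathcal T(1)=\bigcap_{m\ge2}\mathcal T(1-1/m)$, which is therefore nonempty. ∎

## 7. Further discussion

### 7.1. Fluctuations of the extremes

Theorem 1.1 does not give a limit law. We expect Gumbel fluctuations, on the scale $n^{1/3}(\log n)^{-1/3}$ for the maximum and $n^{1/3}(\log n)^{-2/3}$ for the minimum. Our errors exceed these scales only by a power of $\log\log n$. Removing it would require a description of the process during a single visit to the tail.

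### 7.2. Other weights

Apart from (S1)–(S3) and Proposition 2.3, the exponential law enters only through (5.4) and the log-concavity used in Lemma 5.2. A substitute for the latter would be the main step in treating geometric weights or Poisson points.

### 7.3. Microscopic events

Theorem 1.3 allows an error $\eta$ in the rescaled passage times. It therefore does not cover events such as a geodesic passing through a prescribed site, and it says nothing about the exceptional bigeodesics considered in [Bh1].
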